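# On Sum of Squares Representation of Convex Ternary Forms of Large Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** El Khadir proved that convex quaternary quartics are sums of squares, and Mao and Wang proved the same for convex ternary sextics. Outside Hilbert's cases, these are the only two formats for which the literature shows that convexity forces a sum of squares representation. We show that it does so for ternary forms of every sufficiently large degree. Nothing is assumed about the conditioning of the form or the shape of its sublevel sets. The proof bounds a convex form at complex points and then factors the forms that obey such a bound.

## 1. Introduction and Main Result

Let $P_{n,2d}$, $\Sigma_{n,2d}$ and $C_{n,2d}$ be the cones of nonnegative, sum of squares (sos) and convex forms of degree $2d$ in $n$ variables. The first contains the other two. Hilbert [9] showed that $P_{n,2d}=\Sigma_{n,2d}$ exactly when $n\le2$, $d=1$ or $(n,2d)=(3,4)$.

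Parrilo asked whether $C_{n,2d}\subseteq\Sigma_{n,2d}$. Blekherman [2] showed that this fails for fixed $d\ge2$ and large $n$, and Saunderson [15] gave a quartic counterexample in 272 variables. El Khadir [7] proved the inclusion for $(n,2d)=(4,4)$, and conditionally for $(3,6)$. Mao and Wang [12] removed the condition. Both proofs use Cayley–Bacharach descriptions of the sos cone in these two smallest cases. We obtain infinitely many further cases.

**Theorem 1.1.** *There is an absolute constant $d_0$ such that $C_{3,2d}\subseteq\Sigma_{3,2d}$ for all $d\ge d_0$.*

Parrilo's question in three variables therefore has a positive answer in all but finitely many degrees. The threshold is uniform, although the sublevel sets may approach bodies with edges, vertices and flat faces, as for $x^{2d}+y^{2d}+z^{2d}$. Much of the work goes into this uniformity. We do not reach every degree (see Section 7).

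We attach to a convex form $p$ a weight on $\mathbb{CP}^2$ and a *depth* $\delta$, which measures the distance to $\mathbb{RP}^2$. Section 3 shows that $p$ has weighted size at most about $\delta^{-1}$. Sections 4 and 5 show that the part of a form at depth $\delta$ can be factored with a loss of $\delta^{1-c}$. Section 6 combines these facts in a convergent iteration.

The factorization is a curved analogue of weak factorization in Paley–Wiener spaces, where some loss is unavoidable [4]. Our integral formula is of the type introduced by Berndtsson and Andersson [1], and our cells resemble McNeal's polydiscs [13]. For the Euclidean norm, our weight is the extremal function of [3].

## 2. Background and Notation

### 2.1. Conventions

Since $\Sigma_{3,2d}$ is closed, we may assume that the convex form $p$ is positive definite. Then $N=p^{1/2d}$ is a smooth norm, and by John's theorem we may assume $|x|\le N(x)\le2|x|$. Let $\ell_x$ be the differential of $N$ at $x$.

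Fix small constants $\varepsilon$, then $\alpha\ll\varepsilon$, then $\nu\ll\alpha^2$, and let $d$ be large. Put
$$\lambda=\log d,\qquad W=\lambda^{5\varepsilon},\qquad \delta_0=\lambda^{1+3\varepsilon}.$$
No constant depends on $p$ or $d$, and constants $C$ in exponents are absolute.

Functions may take values in a complex $L^2$ space, with bilinear product $a\cdot b$. Put $a^*(z)=\overline{a(\bar z)}$. If $a$ is a vector-valued form, then $a\cdot a^*$ is sos.

### 2.2. Weight and depth

For $z\in\mathbb C^3$ let $z_\varphi=2\operatorname{Re}(e^{i\varphi}z)$. Integrals over a full circle are normalized to be averages. Define
$$v(z)=\int\log N(z_\varphi)\,d\varphi,\qquad u(z)=\log\max_\varphi N(z_\varphi/2)=\log\max_x|\ell_x(z)|,\qquad \delta=1+d(v-u).$$
Both $u$ and $v$ equal $\log N$ at real points, and $u$ is plurisubharmonic (psh). By Kalton, Koldobsky, Yaskin and Yaskina [11], every norm on $\mathbb R^3$ satisfies $\log N(x)=\int\log|x\cdot\xi|\,d\mu(\xi)+C$ for a probability measure $\mu$. Hence $v(z)=\int\log|z\cdot\xi|\,d\mu+C$ is psh too.

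For $F$ homogeneous of degree $jd$, $j\in\{1,2\}$, the size $\|F\|=|F|e^{-jdv}$ is a function on $\mathbb{CP}^2$.

Take a real plane $\Pi$ with unit circle $x_\theta=(\cos\theta,\sin\theta)$ and a real vector $e\notin\Pi$. We use the coordinates
$$z(\zeta,w)=\Big(\frac{\zeta+1}2,\frac{\zeta-1}{2i}\Big)+we,\qquad|\zeta|<1.$$
Write $n=N(x_\theta)$, $\kappa=n+n''\ge0$, and
$$E=e^{i\theta}-\zeta e^{-i\theta},\quad \omega=\frac{|E|}{1-|\zeta|^2},\quad m=\frac{2\operatorname{Re}(\bar wE)}{1-|\zeta|^2},\quad P_\zeta[f]=\int f\,\frac{1-|\zeta|^2}{|E|^2}\,d\theta .$$
The substitution $e^{-i\varphi}=E/|E|$ gives $z_\varphi=(x_\theta+me)/\omega$ and
$$v(z)=P_\zeta[\log N(x_\theta+me)].\tag{2.1}$$
So $v$ is harmonic on each half of the complexification of a real line. We call these discs *leaves*. For a form $f$, $\log\|f\|$ is subharmonic on leaves, so $\|f\|$ attains its maximum on $\mathbb{RP}^2$.

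Let $\eta$ be the distance from $z$ to $\mathbb{RP}^2$. When $w=0$ we have $\eta\asymp1-|\zeta|$ and
$$\delta-1\asymp d\eta\Lambda(\zeta),\qquad \Lambda(\zeta)=\int\kappa\log\frac4{|E|}\,d\theta,\qquad 1\lesssim\Lambda\lesssim\log\frac4\eta.\tag{2.2}$$
To see this, scale $z=x+iy$ so that $N(x)=e^{u(z)}=1$. Then $\ell_x(y)=0$, $|y|\asymp\eta$, and $v-u=\frac1\pi\int_{\mathbb R}\log N(x+ty)\frac{dt}{1+t^2}$. The range $|t|\eta\ge C$ contributes $\asymp\eta$. On the rest use
$$n(\theta)-\ell_{x_{\theta_0}}(x_\theta)=\int_{\theta_0}^\theta\sin(\theta-t)\kappa(t)\,dt.\tag{2.3}$$

### 2.3. Almost holomorphic functions

A quantity is *negligible* if its size is $O((\lambda+\delta)^{-M})$, with $M$ as large as we wish. An implication between such bounds means that any order $M$ in the conclusion follows from a high enough order in the hypothesis. We call $F$ *almost holomorphic* if $\|\bar\partial F\|/d$ is negligible.

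We use two standard theorems.

* **Hörmander** [5]. On a ball in $\mathbb C^2$, let $\Psi$ have Levi form at least $c(z)>0$, and let $g$ be a $\bar\partial$-closed $(0,1)$-form. Then $\bar\partial G=g$ has a solution with $\int|G|^2e^{-2\Psi}\lesssim\int|g|^2e^{-2\Psi}/c$. For a weight on a line bundle over $\mathbb{CP}^2$, the same holds for $c\ge0$ with $c+1$ in the denominator.
* **Ohsawa–Takegoshi** [14]. Let $B\subset\mathbb C^2$ be a ball of radius $T\ge1$ and $\Psi$ psh on $B\times B$. A holomorphic $F$ on the diagonal has a holomorphic extension $G$ with $\int_{B\times B}|G|^2e^{-\Psi}\lesssim T^C\int_B|F|^2e^{-\Psi}$.

The next lemma is proved in Appendix A.

**Lemma 2.1.** *An almost holomorphic function on $\mathbb{CP}^2$ of degree $d$ or $2d$ differs negligibly from a form.*

## 3. An Inequality for Convex Forms at Complex Points

The following bound takes the place of the complex Cauchy–Schwarz inequality of [7].

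**Theorem 3.1.** *For each $\vartheta>0$, we have $\|p\|\lesssim\delta^{\vartheta-1}/\lambda$ wherever $\delta\ge\lambda$.*

*Proof.* Work on the leaf $w=0$, and write $dv=\operatorname{Re}h$ with $h$ holomorphic. For $g$ holomorphic on the closed disc and $k\ge2$,
$$|g(\zeta)|\lesssim\int|g|\,(1-|\zeta|)^{k-1}|E|^{-k}\,d\theta.\tag{3.1}$$
This is Poisson's formula for $g(\cdot)(1-\bar\zeta\,\cdot)^{2-k}$.

Let $\zeta_1=(1-y)e^{2i\theta_1}$ and $g=(p-\ell_{x_{\theta_1}}^{2d})e^{-2h}$. By (2.3), $|g|\lesssim d|\theta-\theta_1|\,|\int_{\theta_1}^\theta\kappa|$ on the boundary. So (3.1) with $k=4$ gives
$$\|p\|(\zeta_1)\lesssim e^{-\delta(\zeta_1)}+dy^2P_{\zeta_1}[\kappa].$$

Now fix $\zeta$, of depth $\delta$, and take $y=(1-|\zeta|)\delta^{\vartheta/3-1}$. If $|\zeta_1-\zeta|\le\delta\eta$, then (2.2) gives $\delta(\zeta_1)\gtrsim\delta^{\vartheta/3}/\log\delta$. Apply (3.1) with $k=6$ to $pe^{-2h}$ on the disc of radius $1-y$. We get $\|p\|(\zeta)\lesssim\delta^{-3}+dy^2P_\zeta[\kappa]$.

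Comparing kernels shows $\eta P_\zeta[\kappa]\lesssim\Lambda(\zeta)/\log(4/\eta)$. The second term is therefore $\lesssim\delta^{2\vartheta/3-1}/\log(4/\eta)$. If $\delta\le\sqrt d$, then $\log(4/\eta)\gtrsim\lambda$. Otherwise $\delta^{\vartheta/3}\ge\lambda$. ∎

## 4. Sums of Squares Near the Real Plane

### 4.1. Charts

For real $x$ with $N(x)=1$, use the chart $z=x+s+iy$ with $s,y\in\ker\ell_x$. Put $\phi(s)=d\log N(x+s)\ge0$, and let $g_h$ be the gauge of the convex set $\{\phi\le h\}$. Then
$$dv(z)=\frac1\pi\int_{\mathbb R}\frac{\phi(s+ty)}{1+t^2}\,dt,\qquad dv(x+iy)=\frac1\pi\sum_\pm\int_0^\infty\arctan g_h(\pm y)\,dh.\tag{4.1}$$
Define the norm $\Gamma_0(y)=\frac1\pi\sum_\pm\int_{\lambda^{10}}^\infty g_h(\pm y)\,dh$. In this section, $|\cdot|$ denotes a Euclidean norm on the chart comparable to $\Gamma_0/\lambda$.

The quantity $(e^{h/d}-1)g_h(y)$ increases with $h$, is at most $N(y)$, and is $\asymp N(y)$ for $h\ge d$. Hence $dN(y)/\lambda\lesssim|y|\lesssim dN(y)$ and $g_h(y)\lesssim|y|/\min(h,\lambda^{10})$. By convexity of $N$, the function $\phi$ is $O(1)$-Lipschitz for $|s|\le c\lambda^{10}$. It is $O(\lambda)$-Lipschitz everywhere. For $|s|,|y|\lesssim W^5$ we obtain:

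* **(a)** $dv$ is $O(1)$-Lipschitz in $s$.
* **(b)** For each $s$ there is a norm $\Gamma_s=\Gamma_0+O(W^6)$ such that $dv-\Gamma_s(y)$ is $O(W^6)$ and changes by $O(1)$ when $y$ moves by $1/W$.
* **(c)** $\delta\asymp1+\lambda|y|$.

Indeed, (a) follows from the first formula in (4.1). For $s=0$, (b) and (c) follow from the second: the levels $h\ge\lambda^{10}$ give $\Gamma_0+o(1)$, and the others give a function with modulus of continuity $O(t\log(\lambda^{10}/t))$. For other $s$, recenter the chart at $x+s$. This changes $dv-\phi(s)$ by $o(1)$, and (a) compares the two norms.

In particular the chart norms vary slowly. By [10, §1.4] there is a partition $\sum\chi_x^2=1$ of $\mathbb{RP}^2$, with bounded overlap, adapted to chart balls of radius $W^2$. Extend each $\chi_x$ by a long Taylor polynomial in $iy$. For $|y|\lesssim W$, both $\bar\partial\chi_x$ and $\sum\chi_x^2-1$ are negligible.

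Let $A(B)$ be the space of restrictions to $B$ of functions with integrable Fourier transform. For $f$ of degree $jd$ put
$$\mathcal A(f)=\sup_x\ \sup_{|s|\le W^5}e^{-j\phi(s)}\|f(x+\cdot)\|_{A(B(s,1))}.$$
This norm is submultiplicative. For forms, $\sup\|f\|\lesssim\mathcal A(f)\lesssim\lambda^C\sup\|f\|$, by the maximum principle and Cauchy's estimates.

### 4.2. Approximation, absorption and extension

Call a function $g$ of degree $2d$ on $\mathbb{RP}^2$ *slow* if $g\asymp p$ and its derivatives of each order $k$ in the charts are $O(\lambda^{k/2}p)$.

**Lemma 4.1.** *A slow function differs negligibly on $\mathbb{RP}^2$ from an sos form that is negligible for $\delta\ge\lambda$. One such form $Q$ satisfies $\mathcal A(p-Q)\lesssim\lambda^{-1/8}$.*

*Proof.* Extend the vector $(\chi_x\sqrt g)_x$ by Taylor polynomials, and cut it off at $|y|\asymp\lambda^{-1/2}$. By (c), its $\bar\partial$ has size $\lesssim\lambda^{1/2}(\lambda^{1/2}|y|)^Me^{-c\lambda|y|}$, which is negligible. Lemma 2.1 gives a form $a$, and we take $a\cdot a^*$.

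For $Q$, mollify $p$ at scale $\lambda^{-1/2}$ in each chart and patch with the $\chi_x^2$. On a unit ball, $pe^{-2\phi(s)}$ is convex and bounded, so its gradient is bounded and of bounded variation. It is thus bounded in the Sobolev space $H^{11/8}$. The mollification error is $O(\lambda^{-1/8})$ in $H^{9/8}\subset A$. ∎

The next two proofs use
$$T_\xi f(z)=\int_{\mathbb R^2}e^{-W^2|s|^2+i\xi\cdot s}f(z-s)\,ds,\qquad f=cW^2\int_{\mathbb R^2} T_\xi^2f\,d\xi .$$
Put $\psi_\xi=jdv+\xi\cdot y$. If $f$ is holomorphic and $|z-z'|\le2/W$, moving the contour and using (a) gives
$$\|T_\xi f\|(z)\lesssim e^{\psi_\xi(z')-\psi_\xi(z)}\int e^{-W^2|s|^2/2}\|f\|(z'+s)\,ds.\tag{4.2}$$

**Lemma 4.2.** *Let $f$ be a real form of degree $2d$, with $\mathcal A(f)\le1$, that is negligible for $\delta\ge\lambda W$. Then $f+W^CQ$ differs negligibly from an sos form.*

*Proof.* Fix a chart. Frequencies $|\xi|\ge\lambda^3$ contribute negligibly, by (4.2). For the others let $c_\xi=\lambda^{-M}+\sup\|T_\xi f\|$, the supremum being over real $|s|\le W^4$. Splitting $f$ into pieces on unit balls gives $\int c_\xi\,d\xi\lesssim W^C$.

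The function $T_\xi f$ is a polynomial of degree at most $2d$. Its size at real points is $O(1)$ for $|s|\le c\lambda^{10}$ and at most $e^{C\lambda^2}$ elsewhere. On the leaf through $z$, the set $|s|\ge K$ has harmonic measure $O(|z|/K)$. Hence $\|T_\xi f\|\lesssim c_\xi$ for $|z|\le2W^3$.

Let $F=e^{-i\xi\cdot z}T_\xi^2f$ on the ball $B$ of radius $W^3$. Extend $F$ from the diagonal of $B\times B$ with the weight $1/|F(z)F(z')|$. Expand the extension in the first variable in an orthonormal basis of the holomorphic functions in $L^2(B,1/|F|)$. This gives $F=a\cdot b$. By the mean value inequality and (4.2), for $|z|\le W^3/2$,
$$|a(z)|^2+|b(z)|^2\lesssim W^C\sup_{B(z,1/W)}|F|\lesssim W^Cc_\xi e^{\psi_\xi(z)}.\tag{4.3}$$
For $|y|\ge CW$, a negligible factor replaces $c_\xi$.

Multiply $a$ and $b$ by $\sqrt c\,W\chi_xe^{i\xi\cdot z/2}$, cut them off at $|y|\asymp CW$, and collect all $x$ and $\xi$ into two vectors, again called $a,b$. (Fine Riemann sums in $\xi$ suffice.) These are almost holomorphic. On $\mathbb{RP}^2$, up to a negligible error,
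$$f=\tfrac12|a+b^*|^2-T,\qquad T=\tfrac12(|a|^2+|b|^2).$$
The oscillating factors cancel in $T$. By (4.3) and Cauchy's estimates, its derivatives of order $k$ are $O(W^{C+k}p)$. If $g$ is the slow function behind $Q$, then $g-W^{-C}T$ is slow for a suitable $C$.

Lemmas 2.1 and 4.1 now give an sos form whose difference from $f+W^CQ$ is negligible on $\mathbb{RP}^2$ and for $\delta\ge C\lambda W$. The maximum principle covers the remaining points. ∎

**Lemma 4.3.** *Let $F$, of degree $d$ or $2d$, be almost holomorphic for $\delta\ge\lambda^{1+2\varepsilon}$, with $\|F\|\le1$ for $\lambda^{1+2\varepsilon}\le\delta\le\delta_0$. There is a form $f$ such that $f-F$ is negligible for $\delta\ge\delta_0$ and $\mathcal A(f)\lesssim W^C\lambda^{3/4}$.*

*Proof.* Work on a chart ball of radius $W^3$. Mollifying radially at scale $\lambda^{-2}$ changes $F$ negligibly. We may then discard $|\xi|\ge\lambda^3$, by integration by parts. Truncate the Gaussian in $T_\xi$ smoothly to $|s|\le1$. Then (4.2) holds for $F$ up to a negligible error, provided $\operatorname{Re}z'=\operatorname{Re}z$ and $\psi_\xi(z')\le\psi_\xi(z)+O(1)$. This is because, by (b), the same inequality holds along the segment from $z$ to $z'$.

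Let $\chi(y)$ pass from $0$ to $1$ across the shell $y_1\le|y|\le2y_1$, where $y_1=C\lambda^{2\varepsilon}$. Put $g=\bar\partial(\chi F)$, and let $c_\xi=\lambda^{-M}+\sup\|T_\xi F\|$, the supremum being over the shell.

*Relevant frequencies.* Let $Y_\xi$ be the subset of $\{|y|\le W^3\}$ where $j\Gamma_0(y)+\xi\cdot y$ is within $W^{12}$ of its minimum. Its area is at least $\lambda^{-C}$. At a point of the shell outside $Y_\xi$, a step of length $1/W$ towards the minimizer lowers $\psi_\xi$ by at least $W$. So $T_\xi F$ is negligible there.

Let $\Xi$ be the set of $\xi$ for which $Y_\xi$ meets the shell. For such $\xi$, the sublinear function $j\Gamma_0(y)+\xi\cdot y$ is at most $W^{12}$ at some unit vector and at least $-W^{12}$ at all of them. Thus $\Xi$ lies within $W^{12}$ of a convex curve of length $O(\lambda)$, and $|\Xi|\lesssim W^C\lambda$.

By polygonal approximation [6], each $\Gamma_s$ is within $1$ of a piecewise linear function on a triangulation of the shell with mesh $1/W$ and $O(W^C\lambda^{1/2})$ vertices. For every $y$ and $\xi$, some vertex $y'$ of the triangle containing $y$ has $\psi_\xi(s+iy')\le\psi_\xi(s+iy)+O(1)$. Let $s$ run over a unit net, and move the contour to height $y'$. The mean value inequality in $z$ and Plancherel's theorem in $\xi$ show that each pair $(s,y')$ contributes $O(W^C)$ to $\int c_\xi^2\,d\xi$. By Cauchy–Schwarz,
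$$\int_\Xi c_\xi\,d\xi\lesssim W^C\lambda^{3/4}.\tag{4.4}$$

*Correction.* Solve $\bar\partial G_\xi=T_\xi g$ with the weight
$$\max\{(1-1/(\lambda y_1))jdv,\ jdv-M\log\lambda\}+|z|^2/W^6.$$
Then $\int\|G_\xi\|^2\lesssim W^Cc_\xi^2|Y_\xi|$, and $G_\xi$ is negligible for $\delta\ge\delta_0/2$. It is holomorphic for $|y|<y_1$.

For $y\in W^{-14}Y_\xi$, (b) gives $\psi_\xi(s+iy)\le\psi_\xi(s)+O(1)$. Average (4.2) over these $y$ and apply Cauchy–Schwarz. The factor $|Y_\xi|$ cancels, and $\|T_\xi G_\xi\|\lesssim W^Cc_\xi$ at real points. Differentiating the Gaussian gives the same bound for two derivatives of $e^{-i\xi\cdot s}T_\xi G_\xi$, and hence for its local $A$-norm. A change to an overlapping chart alters the phase by an affine function and a term that is $o(1)$ in $C^2$, so the bound persists.

The function $\chi F-cW^2\int_\Xi T_\xi G_\xi\,d\xi$ is almost holomorphic, and differs negligibly from $F$ for $\delta\ge\delta_0$. Patch these functions with the $\chi_x^2$, glue to $F$ at depth $\asymp\lambda W$, and apply Lemma 2.1. The bound on $\mathcal A$ follows from (4.4). ∎

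## 5. Extension and Factorization Away from the Real Plane

For a scale $\Delta$, put $R=\Delta^\nu$ and $\sigma=\Delta^{-\alpha}$. This section proves the following two statements.

**Proposition 5.1 (extension).** *Let $\delta_0\le\Delta\le d^{1-\alpha}$. Let $F$, of degree $d$ or $2d$, be almost holomorphic for $\delta\ge\Delta$, with $\|F\|\le1$ for $\Delta\le\delta\le\Delta R^{10}$. There is a form $f$ such that $f-F$ is negligible for $\delta\ge\Delta R^{10}$, and*
$$\|f\|\lesssim\Delta^{C\nu/\alpha}(\Delta/\delta)^{1/2}\quad(\delta_0\le\delta\le\Delta R^{10}),\qquad \mathcal A(f)\lesssim\Delta^{C\nu/\alpha+1/2}\lambda^{3/10}.$$

**Proposition 5.2 (factorization).** *Let $\lambda^{1+4\varepsilon}\le\Delta\le d^{1-\alpha}$. Let $f$ be a form of degree $2d$ that is negligible for $\delta\ge\Delta\sigma^{-2}$, with $\|f\|\le(\Delta/\delta)^{1/2}$ for $\delta\ge\delta_0$. There are vector-valued forms $a,b$ of degree $d$ with*
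$$\|f-a\cdot b\|+\|a\cdot a^*\|+\|b\cdot b^*\|\lesssim\Delta^{1-\alpha/3}/\delta\quad(\delta\ge\delta_0),$$
$$\mathcal A(a)^2+\mathcal A(b)^2\lesssim\Delta^{1-\alpha/3}\lambda^{3/5}.$$

In the lemmas below, $\Delta\ge\lambda^{1+\varepsilon}$ and the cells have depth between $\sigma^C\Delta$ and $\sigma^{-C}\Delta$. Put $\rho=\sqrt{\eta/d}$. Since $d\eta\gtrsim\delta/\lambda\ge\Delta^{\varepsilon/2}$ and $\alpha\ll\varepsilon$,
$$\rho/\eta=(d\eta)^{-1/2}\ \text{ and }\ (\lambda/\delta)^{1/2}\ \text{ are smaller than every power }\sigma^C\text{ that occurs.}\tag{5.1}$$

### 5.1. Cells

Let $|z|\asymp1$, and let $\Pi_z$ be the plane spanned by the $z_\varphi$. For real $f$ put
$$B(z,f)=d\int\frac{N(z_\varphi+f)+N(z_\varphi-f)-2N(z_\varphi)}{N(z_\varphi)}\,d\varphi .$$
If $z=z(\zeta,0)$, this equals $dP_\zeta[D/n]$, where $D=N(x_\theta+\omega f)+N(x_\theta-\omega f)-2n$. The set $S(z)=\{f:B(z,f)\le1\}$ is symmetric and convex. Let $r$ be the largest distance from a point of $S(z)$ to $\Pi_z$.

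**Lemma 5.3.** *Let $f\in S=S(z)$.*

1. *We have $|f|\lesssim\eta$, $D\lesssim\rho\omega$ and $|\ell_{x_\theta}(f)|\lesssim\rho$.*
2. *For each small fixed $c$, there is $w$ with $|w|\le c$ such that $\int\partial_f^2N\lesssim\rho^2$ on the unit circle of $\Pi_{z+wf}$.*
3. *$S\cap\Pi_z$ is comparable to a disc of radius $\rho$. Also $|f|\lesssim\rho+r$ and $r\gtrsim1/(\lambda d)$.*
4. *If $z'\in z+c(S+iS)$ with $c$ small, then $S(z')$ is comparable to $S$.*

*Proof.* The half circle where $|E|\ge1$ gives $B\gtrsim d\eta(|f|/\eta-C)$, so $|f|\lesssim\eta$. Thus $D$ is $O(1)$-Lipschitz and $D\lesssim|E|$. It follows that $B\gtrsim d\eta D(\theta)^2/|E|^2$ for each $\theta$, which is the bound on $D$.

Choose $w$ uniformly in $|w|\le c$. Then $m(\theta)$ has density $O(1/\omega)$ on $[-\omega/2,\omega/2]$. The mean of $\int\partial_f^2N(x_\theta+mf)\,d\theta$ is therefore $\lesssim\int D/\omega^2\lesssim\rho^2$. This proves (2).

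On a circle as in (2), Cauchy–Schwarz for $\nabla^2N$ shows that the odd function $\ell(f)$ has variation $O(\rho)$. It differs from $\ell_{x_\theta}(f)$ by $O(D/\omega)$, and (1) follows.

For $f\in\Pi_z$ with $|f|\lesssim\rho$, we have $D\lesssim\omega|f|\int_{|t-\theta|\le C\omega|f|}\kappa$, so $B\lesssim|f|^2/\rho^2$. For any $f$, $B\lesssim d\lambda|f|$. Together with (1), this gives (3).

Finally, let $J(h)=N(z_\varphi+h)-N(z_\varphi)-\ell_{z_\varphi}(h)$. It is convex, nonnegative, and at most the second difference with step $h$. The second difference at $z_\varphi+h$ with step $f/2$ is at most $J(h+f/2)+J(h-f/2)$. So $B(z',f/2)\lesssim1$. Exchanging $z$ and $z'$ gives (4). ∎

The set $S$ also stays comparable when $\zeta$ moves a bounded hyperbolic distance. Hence the polydiscs of radius $c\eta$ along $\mathbb C\Pi_z$ and $cr$ across it vary slowly. By [10, §1.4], we can cover by such *cells*, with bounded overlap and an adapted partition of unity $\chi_j$. Two cells are *neighbors* if they meet.

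In each cell use Lemma 5.3(2) to choose a base point $z_j=z(\zeta_0,0)$, with $\zeta_0\ge0$, and a vector $e\in CS(z_j)$ at distance $\asymp r$ from $\Pi=\Pi_{z_j}$, such that $\int\partial_e^2N\lesssim\rho^2$. Let $\delta_j=\delta(z_j)$ and $\gamma=\ell_{x_\theta}(e)$. Let $s$ solve
$$(s/n)'=-\gamma/n^2,\qquad s(\theta+\pi)=-s(\theta).$$
Adding $f\in\Pi$ to $e$ adds $f\cdot x_\theta'$ to $s$. After a change of size $O(\rho)$, we may thus assume that *$s$ has no first harmonic*. Rescale $e$ by a factor $\asymp1$ so that $B(z_j,e)=1$. Then
$$|\gamma|+|s|+|s'|\lesssim\rho,\qquad \gamma'^2\le\kappa\,\partial_e^2N,\qquad\int|\gamma'|\lesssim\rho.\tag{5.2}$$

From now on $\eta,\rho,r,\omega_0$ refer to $z_j$. Put
$$Z=\frac{(1-\zeta)(1+\zeta_0)}{(1+\zeta)(1-\zeta_0)},\qquad \eta'=1-|\zeta|\asymp\frac{\eta\operatorname{Re}Z}{|1+\eta Z|^2}.$$
The *box* of the cell is $\{1+|Z|^2<\sigma^{-6}\operatorname{Re}Z,\ |w|<\sigma^{-7}\}$. All estimates remain valid when boxes are enlarged by constant factors.

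### 5.2. A holomorphic minorant of the weight

Define $\beta=N(x_\theta+me)-n-\gamma m\ge0$, and
$$q=\frac45\,\frac{s\gamma'-s^2\kappa/2}n-\frac{\gamma^2}{2n^2},\qquad H=d\int\frac{(e^{i\theta}+\zeta e^{-i\theta})\log n+2w\gamma/n+2w^2qe^{-i\theta}}E\,d\theta .$$
Write $H=h_0+wh_1+w^2h_2$ and $G=dv-\operatorname{Re}H$.

**Lemma 5.4.** *On the box, $G\ge c_1dP_\zeta[\min(\beta,1)]-C$ with $c_1>0$. On the doubled cell and its neighbors, $G\lesssim1$. Where $G\le\sigma^{-7}$, we have $\beta<1$ and*
$$\delta(z)=\delta(z(\zeta,0))+O(\sigma^7\delta_j),\qquad \frac1{\log\Delta}\lesssim\frac{\delta(z(\zeta,0))}{\delta_j\,\eta'/\eta}\lesssim\log\Delta .\tag{5.3}$$

*Proof.* The tangent functional at $x_{\theta+ms}$ gives
$$\beta\ge\beta_0:=\int_\theta^{\theta+ms}\big[m(\theta)\gamma'(t)-\kappa(t)\sin(t-\theta)\big]dt .$$
Let $\epsilon_1=\rho|w|/\eta'$, which is small by (5.1). The function $ms$ is $O(\epsilon_1)$-Lipschitz and $O(\epsilon_1|E|)$. For fixed $t$, the angles $\theta$ whose interval of integration contains $t$ therefore form an interval of signed length $(ms)(t)(1+O(\epsilon_1))$. On it, $n$ and the Poisson kernel change by factors $1+O(\epsilon_1)$, and $m$ changes by $O(\epsilon_1|w|\omega)$. By Fubini's theorem and (5.2),
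$$P_\zeta[\beta_0/n]=P_\zeta[m^2(s\gamma'-s^2\kappa/2)/n]+O(\eta'\epsilon_1^3),\qquad P_\zeta[|\beta_0|]\lesssim\eta'\epsilon_1^2,\qquad|\beta_0|\lesssim\epsilon_1.$$
Insert $\beta\ge\frac45\beta_0+\frac15\min(\beta,1)$ in (2.1) and expand the logarithm. Since $d\eta'\epsilon_1^3\lesssim\sigma^{-C}\rho/\eta\le1$,
$$dv\ge dP_\zeta[\log n+\gamma m/n+qm^2]+c_1dP_\zeta[\min(\beta,1)]-C.$$
Using $\bar E=-\bar\zeta E+(1-|\zeta|^2)e^{-i\theta}$, the first term on the right equals
$$\operatorname{Re}H+2d\,\frac{|w|^2-\operatorname{Re}(\bar\zeta w^2)}{1-|\zeta|^2}\int q .$$
Integration by parts gives $\int s\gamma'/n=\int\gamma^2/n^2$ and $\int(\gamma^2/n^2-s^2\kappa/n)=\int(s'^2-s^2)$. Hence
$$\int q=\frac25\int(s'^2-s^2)-\frac1{10}\int(s'-sn'/n)^2 .$$
All frequencies of $s$ are at least $3$, so $\int s^2\le\frac19\int s'^2$. Also $|n'/n|\le2$. Thus $\int q\ge(\frac{16}{45}-\frac5{18})\int s'^2\ge0$, which proves the lower bound. The upper bound follows from $G\le dP_\zeta[\beta]+|w^2h_2|$ and $B(z_j,e)=1$.

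Suppose $G\le\sigma^{-7}$. The function $\beta+\gamma m$ is $\sigma^{-C}$-Lipschitz. Arguing as for $D$ in Lemma 5.3 gives $\beta\lesssim\sigma^{-C}\rho\omega<1$. So $du(z)$ and $du(z(\zeta,0))$ differ by $O(\sigma^{-C}d\rho)$.

Next, $1/E$ has a primitive that is $O(\log(4/|E|))$. Integration by parts, (5.2) and Cauchy–Schwarz give $|h_1|\lesssim d\rho\sqrt{\lambda\Lambda(\zeta)}$. Also $|h_2|\le\sigma^{-C}$. Altogether the two depths differ by $O(\sigma^{-C}\sqrt{\lambda\delta_j})$, and (5.1) applies. The second part of (5.3) follows from (2.2), because $|E|$ changes by a factor at most $\sigma^{-C}$ over the box. ∎

### 5.3. Localized peak functions

Angles are taken modulo $\pi$.

**Lemma 5.5.** *Each cell has $O(1)$ exceptional angles with the following property. Let $I$ be an arc of length $\eta/R^3$, within $R^3\eta$ of $0$, and at distance at least $10\eta/R^3$ from these angles. If $\operatorname{dist}(f,\Pi)\ge Cr$, then the angles outside $I$ contribute at least $1$ to $B(z_j,f)$.*

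*Proof.* The arcs with $\int_{3I}\kappa\ge c_0$ lie near $O(1)$ angles, which we declare exceptional. Suppose two other disjoint arcs $I_1,I_2$ fail, with vectors $f_1,f_2$. Scale these to the same signed distance $Cr$ from $\Pi$, and put $h=f_1-f_2\in\Pi$.

The complement of $I_1\cup I_2$ contributes at most $1$ to $B(z_j,h/2)$. Choose $C_1$ so that vectors of length $C_1\rho$ in $\Pi$ have $B\ge1$. The two arcs contribute $O(C_1^2c_0)<\frac12$ for such vectors, if $c_0$ is small. By convexity, $|h|\le4C_1\rho$.

Now use $f_1$ outside $I_1$, and $f_1=f_2+h$ on $I_1$. This gives $B(z_j,f_1/2)\lesssim1$, which contradicts the definition of $r$ when $C$ is large. So one more exceptional angle suffices. ∎

Let $\beta_\pm$ be the values of $\beta$ at $m=\pm\omega_0$. For any sign function $\tau(\theta)$, convexity gives $\beta\ge\beta_\tau(\tau m/\omega_0-1)$. On the box the right side is at most $1$, by Lemma 5.3(1). Applying $dP_\zeta$ to it gives the real part of a holomorphic function $wg_\tau(\zeta)-F_0(\zeta)$.

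By averaging over $|w_0|=1$, choose a leaf $w=w_*(\zeta)$ through $(\zeta_0,w_0)$ whose function $m_*$ satisfies $dP_{\zeta_0}[(\beta_++\beta_-)|m_*|/\omega_0]\asymp1$. Take $\tau=\pm\operatorname{sign}m_*$. After lowering both minorants to have $\operatorname{Re}F_0=dP_\zeta[\beta_++\beta_-]$, we obtain
$$A_\pm=wg_\pm-F_0,\qquad c_1\operatorname{Re}A_\pm\le G+C,\qquad X=A_+-A_-=wg .$$
Here $\pm\operatorname{Re}(w_*g_\pm)\ge0$ and $|g(\zeta_0)|\asymp1$.

Each of the following functions takes values in a half-plane through $0$ and is $O(1)$ on the cell:

* $Z$, $(1+\zeta)^{-1}$, $F_0$, $w_*^{\pm1}$, $w_*g_\pm$ and $(w_*g)^{-1}$;
* $\eta/(1-\zeta e^{-2i\theta})$, for each exceptional angle $\theta$;
* holomorphic functions of $\zeta$, real at $\zeta_0$, whose real parts are the restrictions of $G_i+C$ to the three leaves $w=0$ and $w=\pm c(1+\zeta)$, where $i$ is $j$ or a neighbor.

Take these functions for cell $j$ and its neighbors, and rotate each into the right half-plane. Let $\Phi_j$ be $1$ plus the sum of their square roots. Each function is then $O(|\Phi_j|^2)$. Define functions, homogeneous of degree $d$, by
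$$k_j^\mu=\Phi_j^{-M}\exp\big(H+\tfrac{c_1}2(A_-+\mu X)\big),\qquad0\le\mu\le1 .$$
They have size $\asymp1$ on the cell. On the box,
$$\|k_j^\mu\|\lesssim e^{-G/2}|\Phi_j|^{-M},\qquad|X|\gtrsim|w||\Phi_j|^{-4}.\tag{5.4}$$

**Lemma 5.6.** *Neighbors $i,j$ have comparable boxes, and a branch of $\log(k_i^{\mu'}/k_j^\mu)$ is $O(R(|\Phi_j|+|w_j|)^C)$.*

*Proof.* Let $L_j$ be the linear form equal to $1$ on the chart of cell $j$. By Lemma 5.3, $e_j=ce_i+O(\rho)$ with $|c|\asymp1$. Therefore $|L_i/L_j|\asymp1$ and $w_i=O(1+|w_j|+|Z_j|)$. Moreover, $\zeta_i$ is a disc automorphism of $\zeta_j$, up to $O(\rho|w_j|)$, and it matches the base points to within bounded hyperbolic distance. This compares the boxes.

Only $H_i-H_j$, computed in a common chart, needs further argument. By (5.2), $|h_l^{(k)}|\lesssim\sigma^{-C}d\rho^l\eta^{-\max(1,l+k-1)}$ for $l+k\ge1$. Fix $\zeta_j$. The $k$th derivatives in $w_j$ of $\zeta_i$ and $\log L_i$ are $O(\rho^k)$, and those of $w_i$ are $O(\sigma^{-C}\rho^{k-1})$. Hence
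$$|\partial_{w_j}^3(H_i-H_j)|\lesssim\sigma^{-C}d\rho^3/\eta^2\le1 .$$
The real part of $H_i-H_j$ is $G_j-G_i$. Up to an imaginary constant, $H_i-H_j$ is thus bounded on the cell, and it is $O(|\Phi_j|^2)$ on the three chosen leaves. Interpolate in $w_j$ at these three points, which are $\gtrsim|\Phi_j|^{-2}$ apart. ∎

### 5.4. Counting cells

Call cell $j$ *active* at $z$ if $z$ lies in its box and $G,|\Phi_j|,|w|\le R$. Then $|Z|\lesssim R^2$, and (5.3) gives $\delta(z)\ll R^3\delta_j$. If also $\delta(z)\ge\sigma^4\delta_j$, then $z$ lies well inside the box. In total, at most $\Delta^C$ boxes contain a given point.

**Lemma 5.7.** *If $\delta(z)\gtrsim\sigma^4\Delta'$, then $O(R^C(\Delta'/\delta(z))^{1/2})$ cells with $\delta_j\asymp\Delta'$ are active at $z$.*

*Proof.* At the cost of a factor $O(\log^3\Delta)$, fix the dyadic sizes of $\eta$, $r$ and $\eta'$. Let $J$ cells remain. By (5.3), it suffices to show $J\lesssim R^C(\eta/\eta')^{1/2}$.

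All base points are within $O(R^2\eta)$ of $z$. So $J\lesssim R^C$ unless $r\le\eta/R^{10}$, which we now assume. Let $x$ be the direction of the longest $z_\varphi$. Each plane $\Pi_i$ passes within $O(Rr)$ of $x$. By bounded overlap, at most $R^CK^2$ of these planes make an angle below $Kr/\eta$ with a given one, for $K\ge1$. If $\eta'\ge\eta/R^4$, all of them make an angle $O(R^5r/\eta)$ with $\Pi_z$, and again $J\lesssim R^C$. So assume $\eta'<\eta/R^4$. Since $|\Phi_i|\le R$, the direction of $x$ is then at distance $\gtrsim\eta/R^2$ from the exceptional angles of each cell.

A fixed fraction of the planes lie within an angle $c\min(1,r/\rho)$ of each other. For $r\le\rho$ this holds because their angles with $\Pi_z$ are $O(Rr/\eta')$. Among these, $\operatorname{dist}(e_j,\Pi_i)\asymp r$. Select $J'\ge J/(R^CK^2)$ of them with mutual angles at least $Kr/\eta$, where $K$ is a large fixed power of $R$.

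In the coordinates of a selected cell $j$, the selected planes are graphs $x_\theta+m_i(\theta)e$, and $\Pi_z$ is the graph of $m$. At the angle $\theta_x$ of $x$, all these functions are $O(R)$, and the slopes $m_i'(\theta_x)$ are $\gtrsim K/\eta$ apart. We can choose $j$ so that $J'/2-O(1)$ of the slopes lie between $0$ and $m'(\theta_x)$. Indeed, take an extreme plane if $\Pi_z$ lies among the selected ones, and the median plane otherwise.

Call $\theta$ *far* if $|\theta-\theta_x|\ge c\eta/R^3$. For far $\theta$, after discarding $O(1)$ indices, the corresponding values $m_i(\theta)$ lie in order between $0$ and $m(\theta)$. They are at least $KR^{-6}\omega_0$ apart.

Apply Lemma 5.5 to cell $i$, with $f=Ce_j$ and $I$ centered at the direction of $x$. Projection along $e_j$ from $\Pi_i$ to $\Pi_j$ is bi-Lipschitz. Under it, the Poisson kernels and the functions $\omega_0$ of the two cells agree within factors $R^C$. Let $D_i$ be the second difference of $\beta$, as a function of $m$, at $m_i$ with step $R^C\omega_0$. We obtain
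$$dP_{\zeta_0}[1_{\rm far}D_i]\gtrsim R^{-C}.$$
For $K$ large these differences use disjoint intervals. Number them starting from $m(\theta)$. Since $\beta$ is convex and vanishes to second order at $0$, we have $\beta\gtrsim\sum_i(i-1)D_i$ at far angles. Also $P_\zeta\gtrsim R^{-4}(\eta'/\eta)P_{\zeta_0}$. Lemma 5.4 now gives $R\gtrsim R^{-C}(\eta'/\eta)J'^2$. ∎

### 5.5. A reproducing formula

A *packet* for three intersecting cells is a holomorphic function of degree $d$ on their box, of size $O(R^C)$, that is negligible wherever none of the three is active. Cut off near the boundary of the box, it is almost holomorphic on $\{\delta\ge\sigma^4\delta_j\}$.

Let $\Omega=\sum\pm z_0'\,dz_1'\wedge dz_2'$. We measure sizes in the coordinates $((\zeta-\zeta_0)/\eta,w)$, in which a cell has unit size.

**Lemma 5.8.** *For degree $d$ and for degree $2d$ there are kernels $h_{ijk}(z,z')$, defined for $z'$ in cells $i,j,k$, with the following properties.*

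1. *In degree $d$, $e^{dv(z')}h_{ijk}(\cdot,z')$ is a packet. In degree $2d$, $e^{2dv(z')}h_{ijk}(\cdot,z')$ is an integral, of bounded total mass, of products of two packets.*
2. *Let $\psi$ be a sum of some of the $\chi_j$, all with $\sigma^4\delta_j\le\delta(z)$, and let $\psi=1$ near $z$. Let $F$ be almost holomorphic and $O(\Delta^C)$ on $\operatorname{supp}\psi$. Suppose that at each point of $\operatorname{supp}\bar\partial\psi$, either $F$ is negligible or all cells containing the point are inactive at $z$. Then, up to a negligible error,*
$$F(z)=\sum_{i,j,k}\int\psi F\chi_i\,h_{ijk}(z,\cdot)\,\bar\partial\chi_j\wedge\bar\partial\chi_k\wedge\Omega.\tag{5.5}$$

*Proof.* Put $K_j=(L_jk_j^{\mu_j})(z)/(L_jk_j^{\mu_j})(z')$. In degree $2d$, use $k_j^{\mu_j}k_j^{\mu_j'}$ in place of $k_j^{\mu_j}$. Divided differences in $w$ and then in $\zeta$ give holomorphic vectors $y_{ij}=-y_{ji}$ with
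$$\det(z,z',y_{ij})=\log(K_j/K_i).$$
All vectors are taken modulo $z$. Then $y_{ij}+y_{jk}+y_{ki}=g_{ijk}z'$ with $g_{ijk}$ holomorphic. These quantities are affine in the parameters $\mu$. By Lemma 5.6 and Cauchy's estimates they are $O(R(|\Phi_l|+|w_l|)^C)$ for each $l\in\{i,j,k\}$. Here we use that $|\Phi_l|$ changes by a bounded factor when $\zeta$ moves by $O(\rho\sigma^{-7})$, by Harnack's inequality.

Put $V_{ij}=y_{ij}\int_0^1K_i^{1-t}K_j^t\,dt$. The divided difference identities for the exponential give
$$\det(z,z',V_{ij})=K_j-K_i,\qquad V_{ij}+V_{jk}+V_{ki}=h_{ijk}z',\tag{5.6}$$
where
$$h_{ijk}=\pm\det(z,y_{ij},y_{ik})\int_{\rm simplex}K_i^{t_i}K_j^{t_j}K_k^{t_k}\,dt+g_{ijk}\int_0^1K_j^{1-t}K_k^t\,dt .$$
Average $K$, $V$ and $h$ over independent parameters $\mu$, each with a smooth density compactly supported in $(0,1)$. The linear relations (5.6) persist.

In each integrand some exponent $t_l$ is at least $1/3$. Integration by parts in $\mu_l$ gains $(1+|X_l|)^{-M}$. By (5.4), the total gain is $e^{-G_l/6}$ times any desired negative power of $|\Phi_l|+|w_l|$. This proves (1) in degree $d$. In degree $2d$, expand the coefficient in monomials in $\mu$ and $\mu'$, and average the two groups separately. The same bounds apply to $K$ and $V$.

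For (2), fix $z$. Remove from $\psi$ the cells whose box does not contain $z$. Their neighbors are inactive, so the hypothesis persists. Choose $\xi(z')$ of least norm with $\det(z,z',\xi)=1$. Then $\bar\partial\xi=\mathcal Bz'$, where $\mathcal B\wedge\Omega$ is the Bochner–Martinelli kernel, up to a constant. By (5.6),
$$V_{ij}-(K_j-K_i)\xi=f_{ij}z',\qquad \bar\partial f_{ij}=-(K_j-K_i)\mathcal B,\qquad h_{ijk}=f_{ij}+f_{jk}+f_{ki},$$
with $f_{ij}=O(1/|z-z'|)$ near $z$. Hence, away from $z$,
$$\bar\partial\Big(\sum\chi_if_{ij}\bar\partial\chi_j-\sum\chi_jK_j\mathcal B\Big)=\sum\chi_ih_{ijk}\,\bar\partial\chi_j\wedge\bar\partial\chi_k .$$
Multiply by $\psi F\Omega$ and apply Stokes' theorem. Since $K_j(z,z)=1$, the singularity contributes a fixed multiple of $F(z)$, which we absorb into $h$. The term containing $\bar\partial(\psi F)$ is negligible. ∎

### 5.6. Proofs of the two propositions

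*Proof of Proposition 5.1.* Use the preceding construction with $\sigma=\Delta^{-\alpha/10}$ and the cells with $\Delta R\le\delta_j\le\Delta R^9$. Since $\Delta\le d^{1-\alpha}$, we have $\eta|Z|\lesssim1$ on their boxes.

For $\delta_j\ge\Delta R^6$, multiply $k_j^\mu$ by $e^{RZ}$. Lemma 5.6 still holds. If $\delta(z)\le2\Delta R^5$, then for these cells either $G\ge\sigma^{-7}\gg R|Z|$, or $\operatorname{Re}Z=o(1)$ by (5.3). On the cell itself $\operatorname{Re}Z\ge\frac12$. So in the bound for $k_j^\mu(z)/k_j^\mu(z')$, the factor $e^{-G/2}$ is replaced by $e^{-G/4-R/4}$, and these cells behave as inactive ones.

Thus (5.5) holds for $\Delta R^5\le\delta(z)\le2\Delta R^5$. Its right side is almost holomorphic for $\sigma\Delta\le\delta\le2\Delta R^5$. By Lemma 5.7 it has size $O(R^C(\Delta/\delta)^{1/2})$ there. Glue it to $F$ across the shell where they agree.

Repeat with $\Delta_n=\Delta^{(1-\alpha/10)^n}$ until $\Delta_n\le\lambda^{1+2\varepsilon}$. Each step reads only the packets made in the previous step, so the orders of negligibility do not deteriorate. The losses multiply to $\prod\Delta_n^{C\nu}\le\Delta^{C\nu/\alpha}$. Divide the result by $\Delta^{C\nu/\alpha}(\Delta/\lambda)^{1/2}$, apply Lemma 4.3, and multiply back. Since $W^C\le\lambda^{1/20}$, the stated bounds follow. ∎

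*Proof of Proposition 5.2.* Use the cells with $\sigma\Delta/R^4\le\delta_j\le R\Delta/\sigma^2$. Formula (5.5) holds for $f$ at every point with $\delta\ge\sigma\Delta$. By Lemma 5.8(1), it writes $f$ as an integral of products of two packets, with coefficients $O(R(\Delta/\delta_j)^{1/2})$.

Give each factor a square root of its coefficient. We obtain vectors $a,b$, almost holomorphic for $\delta\ge\sigma\Delta$, with $f-a\cdot b$ negligible there. Lemma 5.7 gives
$$\|a\|^2+\|b\|^2\lesssim R^C(\Delta/\delta)^{1/2}\le R^C\sigma^{-1/2}.$$
Each component is supported in a set $\{|\zeta|<1\}$, which is disjoint from its complex conjugate. So $a\cdot a^*=b\cdot b^*=0$.

Extend $a$ and $b$ to forms by Proposition 5.1 at scale $\sigma\Delta$. For $\delta\ge\sigma\Delta R^{10}$, the three forms in the statement are negligible. For smaller $\delta\ge\delta_0$,
$$\|a\|^2+\|b\|^2+\|f\|\lesssim\Delta^{C\nu/\alpha}\sigma^{1/2}\Delta/\delta .$$
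Also $\mathcal A(a)^2+\mathcal A(b)^2\lesssim\Delta^{C\nu/\alpha}\sigma^{1/2}\Delta\lambda^{3/5}$. Since $\nu\ll\alpha^2$, this proves the proposition. ∎

## 6. Proof of the Main Theorem

Put $\vartheta=\alpha/10$, and define a norm on real forms of degree $2d$ by
$$\|f\|_*=\max\Big\{\lambda^{9/10}\sup_{\delta\ge\delta_0}\delta^{1-\vartheta}\|f\|,\ \ \lambda^{1/10}\mathcal A(f)\Big\}.$$
By Theorem 3.1 and Lemma 4.1, $\|p-Q\|_*\le1$ for large $d$.

**Claim.** *If $\|f\|_*\le1$, then $f+\frac14Q=S+f'$ with $S$ sos and $\|f'\|_*\le\frac12$.*

**Decomposition by depth.** Let $\Delta_k=2^k\lambda^{1+4\varepsilon}$ for $0\le k\le K$, where $K$ is the last index with $\Delta_K\le d^{1-\alpha}$. For $\delta\ge\Delta_k$ we have $\|f\|\le c_k:=\lambda^{-9/10}\Delta_k^{\vartheta-1}$. Let $f_k$ be the real part of the form given by Proposition 5.1 at scale $\Delta_k$, and put $f_{K+1}=0$. Then
$$f=(f-f_0)+\sum_{k=0}^Kg_k,\qquad g_k=f_k-f_{k+1}.$$

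**The pieces $g_k$.** After division by $C\Delta_k^{C\nu/\alpha}c_k$, each $g_k$ satisfies the hypotheses of Proposition 5.2. For $k=K$ the negligibility hypothesis is empty, because $\delta\lesssim d\ll\Delta_K^{1+2\alpha}$. With the resulting forms $a,b$, rescaled, write
$$g_k=\tfrac12(a+b^*)\cdot(a^*+b)+g_k',\qquad g_k'=g_k-\tfrac12(a\cdot b+a^*\cdot b^*)-\tfrac12(a\cdot a^*+b\cdot b^*).$$
The first term is sos. The two propositions give $\|g_k'\|\lesssim\lambda^{-9/10}\Delta_k^{-\alpha/5}/\delta$ for $\delta\ge\delta_0$, and $\mathcal A(g_k')\lesssim\lambda^{-3/10}\Delta_k^{-\alpha/5}$. Hence $\sum_k\|g_k'\|_*\lesssim\lambda^{-\alpha/5}$.

**The piece $f-f_0$.** It is negligible for $\delta\ge\lambda W$, and $\mathcal A(f-f_0)\lesssim\lambda^{-1/10}$. By Lemma 4.2, $f-f_0+W^C\lambda^{-1/10}Q$ is sos up to a negligible form. For small $\varepsilon$ and large $d$, we have $W^C\lambda^{-1/10}\le\frac14$. This proves the claim.

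Apply the claim to $p-Q$, then to twice the remainder, and so on. After $n$ steps,
$$p=\Big(1-\frac14\sum_{i<n}2^{-i}\Big)Q+S_n+r_n,\qquad S_n\in\Sigma_{3,2d},\quad\|r_n\|_*\le2^{-n}.$$
Since $Q$ is sos and $\Sigma_{3,2d}$ is closed, $p$ is sos. This proves Theorem 1.1. ∎

## 7. Remarks on the Remaining Cases

The natural strengthening of Theorem 1.1 is that $C_{3,2d}\subseteq\Sigma_{3,2d}$ for every $d$, and we have not proved this. The contraction in Section 6 gains only a small power of $\log d$, because of the behavior near edges and vertices of the sublevel set. The threshold $d_0$ from this proof is therefore enormous, and we have not computed it.

Theorem 3.1 holds in any number of variables, since it concerns one plane at a time. The frequency count (4.4) and Lemma 5.7 are specific to three variables. In four variables one expects the exponent $1/2$ in Lemma 5.7 to become $1$, which would use up the whole gain from Theorem 3.1. An extension along these lines would have to exploit cancellation between different leaves.

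## Appendix A. Proof of Lemma 2.1

Put $V=jdv$, $U=jdu$ and $t=\lambda+\delta$. Near $\mathbb{RP}^2$, define $V_0\ge0$ by $\cosh2V_0=|z|^2/|z\cdot z|$. This is the function $v$ of the Euclidean norm minus $\frac12\log|z\cdot z|$, so it is psh. Also $V_0\asymp\eta$, and $V_0^2$ is strictly psh for $\eta<c$.

For a point $a$, let $\varrho=t(a)/d$ and let $D$ be the chordal distance to $a$. For large $C$, the function
$$k=C\big(V_0/\varrho-\log(1+V_0/\varrho)\big)-\tfrac12\log(1+D^2/\varrho^2)$$
has Levi form $\gtrsim(\varrho+\eta)^{-2}$, because $\varrho+\eta\lesssim\varrho+D$. With $\epsilon=C_M/t(a)$, put
$$\Psi_a=\max\big\{V-\epsilon(V-U)+Mk,\ \ V-\tfrac\epsilon2(V-U)+M\log\varrho\big\}.$$
Since $V-U\gtrsim d\eta$, the second entry is the larger where $\eta\asymp c$, provided $\varrho$ is small. So $\Psi_a$ extends to a global psh weight. If $\varrho$ is not small, take $\Psi_a=V$. In both cases
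$$\Psi_a(a)\ge V(a)-C,\qquad\Psi_a\le V+C-M\log(1+D/\varrho).$$

Given a probability measure $\pi$, set $m(z)=\int(1+d\operatorname{dist}(z,b))^{-6}\,d\pi(b)$. Let $\Psi$ be the maximum of $\Psi_a-\frac12\log m(a)-M\log t(a)$ over a fine finite net. The entry for $a$ is at most $V-\frac12\log m-(M-3)\log(t(a)+dD)+C$. By (2.2), $t(a)+dD\gtrsim\max(\lambda,t/\lambda)\ge\sqrt t$. Hence
$$-M\log t-C\le\Psi-V+\tfrac12\log m\le-\tfrac{M-3}2\log t+C .$$
An entry close to the maximum has $t(a)+dD\lesssim t^2$. If it comes from the second branch of $\Psi_a$, or from $\Psi_a=V$, then even $d\lesssim t^2$. So the Levi form of $\Psi$, plus the Fubini–Study form, is $\gtrsim d^2t^{-4}$.

Since $d^4\int m\lesssim1$, Hörmander's theorem gives a form $f$ with
$$d^4\int\|F-f\|^2t^{M-3}m\lesssim d^2\int\|\bar\partial F\|^2t^{2M+4}m\lesssim1 .$$
On balls of radius $1/(\lambda d)$, $V$ varies by $O(1)$. The mean value inequality, with its $\bar\partial$ error term, gives $\int\|F-f\|^2t^{M-7}\,d\pi\lesssim1$, uniformly in $\pi$. This expression is convex in $f$ and linear in $\pi$, and the probability measures form a compact convex set. The minimax theorem [8] therefore gives a single form $f$ with $\sup\|F-f\|^2t^{M-7}\lesssim1$. ∎
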